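\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\veps}{\varepsilon}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
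\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Decay Rate of the Least Singular Value\\ for Polynomials of Gaussian Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider arbitrary non-commutative polynomials, with scalar or matrix coefficients, in independent GUE or complex Ginibre matrices of dimension $N$. Unless the limiting singular value distribution has an atom or a gap at zero, its mass on $[0,\veps]$ is of order $\veps^{1/\kappa}$ for a rational number $\kappa$. We prove that the least singular value is then $N^{-\kappa+o(1)}$ with probability tending to one. No irreducibility or stability condition is imposed. For homogeneous linear polynomials with arbitrary matrix coefficients we also classify all singularities at the origin. Here $\kappa=(\nu+1)/2$, where $\nu$ is the smallest number of semisimple diagonal blocks in a triangular form of the coefficients.
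\end{abstract}

\section{Introduction}

The least singular value of an $N\times N$ matrix with centered i.i.d.\ entries of variance $N^{-1}$ is of order $N^{-1}$. This was shown by Edelman \cite{Ede} for Gaussian entries and by Rudelson and Vershynin \cite{RV1,RV2} for subgaussian ones. The scale can be guessed from the quarter-circle law. Its density is positive at the origin, so the interval $[0,N^{-1}]$ should contain about one singular value.

The same guess can be made for a non-commutative polynomial $p(\mb X)$ in independent Wigner matrices $\mb X_1,\dots,\mb X_l$. Its singular value distribution converges to the distribution $\rho_p$ of $|p(\fs)|$, where $\fs=(\fs_1,\dots,\fs_l)$ is a free semicircular family \cite{Voi}. The Stieltjes transform of $\rho_p$ is algebraic \cite{SS}. If there is neither an atom nor a gap at the origin, then $\rho_p([0,\veps])$ is therefore of order $\veps^{1/\kappa}$ for some rational $\kappa$, and one expects
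\begin{equation}\label{eq guess}
\smin(p(\mb X))=N^{-\kappa+o(1)}.
\end{equation}
The difficult half of \eqref{eq guess} is the lower bound. It does not follow from a local law, even an optimal one such as those in \cite{EKN,FKN}, because a local law allows a few singular values to lie arbitrarily far below the expected scale. For real symmetric matrices \eqref{eq guess} is even false, since the commutator $\mb X_1\mb X_2-\mb X_2\mb X_1$ is singular whenever $N$ is odd.

In the complex case the exponent has been identified for particular models. It is $(r+1)/2$ for a product of $r$ independent Ginibre matrices \cite{KZ}. For a Ginibre matrix shifted to the edge of the circular law, the optimal lower bound with exponent $3/4$ is proved in \cite{CES}. Both works use exact formulas. For non-composite self-adjoint polynomials $q$, the bulk universality theorem of Guionnet, Huang and Wang \cite{GHW} gives \eqref{eq guess} for $p=q-E$, with $\kappa=1$, at bulk energies $E$ outside a finite set. Points where the density vanishes or blows up are not covered.

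For general non-Hermitian polynomials, quantitative lower bounds on $\smin(p-z)$ were obtained by Cook, Guionnet and Husson \cite{CGH} in degree two and by Han \cite{Han1,Han2} in all degrees. Their purpose is to prove convergence to the Brown measure (see also \cite{CKMYZ}), for which the value of the exponent is irrelevant. Han's bounds exclude the shift $z=p(0)$, and the behaviour at this shift is posed as a question in \cite{Han1}.

The possible values of $\kappa$ have also been studied. Fronk, Kr\"uger and Nemish \cite{FKN} classified the edges of self-adjoint quadratic polynomials and found blow-ups only in reducible cases. For homogeneous linear polynomials $\sum_iA_i\otimes\fs_i$, the singularity at the origin was computed by Kr\"uger and Renfrew \cite{KR} when the coefficients describe a variance profile, see also \cite{Kol}. For general Hermitian coefficients, Kargin \cite{Kar} characterized the case in which there is no singularity.

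In this paper we prove \eqref{eq guess} for all polynomials in GUE matrices, with arbitrary square matrix coefficients (Theorem~\ref{thm main}). This includes all polynomials in complex Ginibre matrices and their adjoints, at every fixed shift. We also compute $\kappa$ for every homogeneous linear polynomial (Theorem~\ref{thm depth}). We do not treat non-Gaussian entries, and our probability bounds are weaker than polynomial in $N$.

As in \cite{FKN}, the polynomial is linearized and the linearization is regularized to recover a Ward identity. There, for quadratic polynomials, the matrix Dyson equation is brought down to a scalar equation by an explicit computation. A scalar parameter also appears here, as we let the regularization be a positive matrix $Y$, which we choose such that the solution $M$ of the Dyson equation satisfies
\begin{equation}\label{eq idea}
Y^{1/2}(\Im M)Y^{1/2}\sim m I
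\end{equation}
for a scalar $m$. This is a form of operator scaling \cite{Gur}, whose connection with matrix-valued semicircular elements was used in \cite{MS,Kar}. Under \eqref{eq idea} all error estimates depend on $Nm$ alone. The method of random characteristics of von Soosten and Warzel \cite{vSW} then determines the regularized log-determinant up to an error $o(\log N)$, without any stability assumption.

This precision is enough to detect a single singular value that is too small by a power of $N$. As in \cite{Han1}, we bring the linearization to block triangular form with irreducible diagonal blocks. The off-diagonal blocks influence $\kappa$, but they do not enter the unregularized determinant. An anticoncentration estimate is thus needed only for irreducible linearizations, where we prove it directly.

\subsection*{Notations}

Matrices whose dimension is proportional to $N$ are written in boldface, and $R\in\C^{d\times d}$ is identified with $R\otimes\mb I_N$. We write $\underline{\mb R}=(\mathrm{id}\otimes N^{-1}\Tr)\mb R\in\C^{d\times d}$ for the normalized partial trace. The operator norm is $\Vert\cdot\Vert$, and $\Vert R\Vert_2^2=\Tr R^*R$ is not normalized. The $r$-th largest singular value of $R$ is $\sigma_r(R)$. A vector $v\in\C^k\otimes\C^N$ is identified with the $N\times k$ matrix $\hat v$ whose columns are its $k$ components.

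Constants $c,C>0$ may depend on the polynomial but not on $N$, which is always large. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Further dependencies are shown by subscripts.

\section{Main results}

\begin{assumption}
The matrices $\mb X=(\mb X_1,\dots,\mb X_l)$ are independent $N\times N$ GUE matrices whose entries have variance $N^{-1}$. The polynomial $p$ is a fixed square matrix with entries in $\C\langle x_1,\dots,x_l\rangle$.
\end{assumption}

We do not require $p$ to be self-adjoint. Since $(\mb X_1+\I\mb X_2)/\sqrt2$ is a complex Ginibre matrix, polynomials in Ginibre matrices and their adjoints are included.

\begin{definition}[Critical polynomials]
Let $\fs$ be a free semicircular family in a von Neumann algebra with faithful normal tracial state $\tau$, and let $\rho_p$ be the spectral distribution of $|p(\fs)|$. We call $p$ \textbf{critical} if $0\in\supp\rho_p$ and $\rho_p(\{0\})=0$.
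\end{definition}

\begin{remark}
Only critical polynomials need to be considered. If $0\notin\supp\rho_p$, then $\smin(p(\mb X))$ has a positive limit by \cite{HT}. If $\rho_p(\{0\})>0$, then the linearization of $p$ is not full (see Section~\ref{sec lin}), and $p(\mb X)$ is singular for every $\mb X$.
\end{remark}

\begin{prop}[Singularity exponent]\label{prop exponent}
For every critical $p$ there is a rational number $\kappa=\kappa(p)>\frac12$ such that $\rho_p([0,\veps])\sim\veps^{1/\kappa}$ for $0<\veps\le1$.
\end{prop}

This is essentially known, compare \cite{SS,Miy}. We give a short proof in Section~\ref{sec density}, since we need the strict inequality $\kappa>\frac12$. Our main result is the following.

\begin{theorem}[Decay rate of the least singular value]\label{thm main}
Let $p$ be critical and $\kappa=\kappa(p)$. For all $\veps,D>0$,
\[
\Pb\Big(\big|\log\smin(p(\mb X))+\kappa\log N\big|>(\log N)^{\frac12+\veps}\Big)\lesssim_{\veps,D}(\log N)^{-D}.
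\]
\end{theorem}

A non-constant self-adjoint polynomial in $\fs$ with scalar coefficients has no eigenvalues \cite{SS}. The theorem therefore applies at every point of its spectrum.

\begin{corollary}[Distance to the nearest eigenvalue]
Let $q$ be a non-constant self-adjoint polynomial with scalar coefficients and let $E\in\Spec(q(\fs))$. Then, with probability tending to one,
\[
\dist\big(E,\Spec(q(\mb X))\big)=N^{-\kappa(q-E)+o(1)}.
\]
\end{corollary}

For example, the reducible quadratic polynomials in \cite{FKN} have density blow-ups with exponents $-\frac12$, $-\frac13$ and $-\frac14$. The corresponding values of $\kappa$ are $2$, $\frac32$ and $\frac43$.

Our second result computes the exponent for homogeneous linear polynomials. To state it we need some terminology.

\begin{definition}[Pencils and their depth]
A \textbf{pencil} is a polynomial $L=A_0+\sum_{i=1}^lA_ix_i$ with $A_i\in\C^{k\times k}$. It is equivalent to $R_1LR_2$ for all invertible $R_1,R_2\in\C^{k\times k}$. For a subspace $\mc W\subset\C^k$ put $A\mc W=\sum_{i=0}^lA_i\mc W$. The pencil is
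\begin{enumerate}
\item \textbf{full} if $\dim A\mc W\ge\dim\mc W$ for all $\mc W$;
\item \textbf{irreducible} if it is full and equality holds only for $\mc W=0$ and $\mc W=\C^k$;
\item \textbf{semisimple} if it is equivalent to a direct sum of irreducible pencils.
\end{enumerate}
The \textbf{depth} $\nu(L)$ of a full pencil is the smallest $\nu$ such that $L$ is equivalent to a block upper triangular pencil with $\nu$ semisimple diagonal blocks.
\end{definition}

We call $\mc W$ \emph{tight} if $\dim A\mc W=\dim\mc W$. A non-trivial tight subspace brings a full pencil to block triangular form with two full diagonal blocks. By induction, every full pencil is equivalent to a block upper triangular one with irreducible diagonal blocks. In particular $1\le\nu(L)\le k$.

\begin{theorem}[Singularities of homogeneous pencils]\label{thm depth}
Let $L=\sum_{i=1}^lA_ix_i$ be full. Then $L$ is critical and $\kappa(L)=(\nu(L)+1)/2$. Consequently, with probability tending to one,
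\[
\smin\Big(\sum_{i=1}^lA_i\otimes\mb X_i\Big)=N^{-\frac{\nu(L)+1}2+o(1)}.
\]
\end{theorem}

\begin{remark}
The exponent corresponds to a density blow-up $|E|^{-(\nu-1)/(\nu+1)}$. If the span of the $A_i$ has a basis of matrix units, this is the singularity degree of \cite{KR}. The non-singular case of \cite{Kar} is $\nu=1$. Every depth occurs, since the upper triangular Toeplitz pencil with first row $(x_1,\dots,x_k)$ has depth $k$.
\end{remark}

\section{Linearization}\label{sec lin}

Higman's identity \cite{Hig}
\[
\begin{pmatrix}a+bc&0\\0&1\end{pmatrix}
=\begin{pmatrix}1&-b\\0&1\end{pmatrix}
\begin{pmatrix}a&b\\-c&1\end{pmatrix}
\begin{pmatrix}1&0\\c&1\end{pmatrix},
\]
applied repeatedly, gives $p\oplus I=P_1LP_2$. Here $L$ is a pencil and $P_1,P_2$ are matrix polynomials with polynomial inverses. The factors $P_j^{\pm1}$ are bounded at $\fs$, and also at $\mb X$ on the event
\[
\Omega=\{\max_i\Vert\mb X_i\Vert\le3\},\qquad \Pb(\Omega^c)\lesssim e^{-cN}.
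\]
They change singular values only by bounded factors. It thus suffices to prove Proposition~\ref{prop exponent} and Theorem~\ref{thm main} for pencils.

We use two known facts. First, $L(\fs)$ is injective if and only if $L$ is full \cite{MSY}. Second, if $L$ is full and $N\ge k$, then $\det\sum_{i=0}^lA_i\otimes\Xi_i$ is not identically zero as a function of $\Xi_0,\dots,\Xi_l\in\C^{N\times N}$ \cite{DM}. One may take $\Xi_0$ invertible, and then equal to the identity. Hence $\mb L=L(\mb X)$ is almost surely invertible.

From now on $L$ is full. We set $d=2k$ and define its Hermitization and the self-energy operator by
\[
H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix}=K_0+\sum_{i=1}^lK_ix_i,\qquad \Gamma[R]=\sum_{i=1}^lK_iRK_i .
\]
For $Z\in\C^{d\times d}$ with $\Im Z>0$, the matrix $M=(\mathrm{id}\otimes\tau)(H(\fs)-Z)^{-1}$ is the unique solution with $\Im M>0$ of the Dyson equation
\begin{equation}\label{eq DE}
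-M^{-1}=Z-K_0+\Gamma[M],
\end{equation}
see \cite{HT,HRS}. For $Z=\I Y$ with $Y>0$ we write $M=M(Y)$, $V(Y)=\Im M(Y)$ and $\mb G(Y)=(H(\mb X)-\I Y)^{-1}$. We introduce
\begin{align*}
F(Y)&=(\Tr\otimes\tau)\log|H(\fs)-\I Y|,&\mu(Y)&=\Tr YV(Y),\\
F_N(Y)&=\log|\det(H(\mb X)-\I Y)|,&\mu_N(Y)&=\Tr Y\Im\mb G(Y).
\end{align*}
A scalar argument $\eta$ stands for $\eta I$. If $\lambda_a$ are the singular values of $\mb L$, then
\begin{equation}\label{eq scalar}
F_N(\eta)=\sum_a\log(\lambda_a^2+\eta^2),\qquad
\mu_N(\eta)=\sum_a\frac{2\eta^2}{\lambda_a^2+\eta^2},\qquad
\mu(\eta)=d\int\frac{\eta^2\rho_L(\dd x)}{x^2+\eta^2}.
\end{equation}

We have $\dd F=\Tr(V\,\dd Y)$, so $F$ is increasing in $Y$, and the same holds for $F_N$. With $H_Y=Y^{-1/2}H(\fs)Y^{-1/2}$,
\begin{equation}\label{eq F mu}
F(Y)=\log\det Y+\tfrac12(\Tr\otimes\tau)\log(1+H_Y^2),\qquad
\theta\partial_\theta F(\theta Y)=\mu(\theta Y)=(\Tr\otimes\tau)\frac{\theta^2}{H_Y^2+\theta^2}.
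\end{equation}
Differentiating \eqref{eq DE} gives $\Tr M^{-1}\dd M=\Tr M\,\dd Z+\Tr M\Gamma[\dd M]$. It follows that
\begin{equation}\label{eq F formula}
F(Y)=-\log|\det M|+\tfrac12\Re\Tr M\Gamma[M],
\end{equation}
because the two sides have the same differential and their difference vanishes along $Y=\theta I$ as $\theta\to\infty$.

By uniqueness in \eqref{eq DE} and the Tarski--Seidenberg theorem, $V$ and $\mu$ are semialgebraic functions of $Y$. We recall two standard properties \cite{BCR}. A semialgebraic family of non-empty sets has a semialgebraic selection. A semialgebraic function of $\eta>0$ is, for small $\eta$, continuously differentiable and either zero or of the form $a\eta^\beta(1+o(1))$ with $a\ne0$ and $\beta$ rational. Now $\mu(\eta)\gtrsim\eta^2$ for $\eta\le1$, and $\mu(\eta)\to0$ as $\eta\to0$ because $L(\fs)$ is injective. Hence
\begin{equation}\label{eq alpha}
\mu(\eta)=a\eta^\alpha(1+o(1)),\qquad F(\eta)-F(0)\sim\eta^\alpha
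\end{equation}
for some $a>0$ and rational $\alpha\in(0,2]$. In particular $F(0):=\lim_{\eta\searrow0}F(\eta)$ is finite. The proof of Proposition~\ref{prop exponent} will show that $L$ is critical exactly if $\alpha<2$, and that then $\kappa=1/\alpha$.

\subsection{Local law for the linearization}

We now state the ingredients of the proof of Theorem~\ref{thm main}. The first is a local law that is uniform in the regularization.

\begin{prop}[Local law]\label{prop LL}
Let $Y>0$ and $n\ge1$ satisfy $Y\ge\frac nNV^{-1}$, where $V=V(Y)$. Let $0<\delta\le\frac14$. With probability at least $1-C\exp(-c\delta^2n^2/\log N)$,
\[
\big\Vert V^{-1/2}\big(\underline{\mb G(Y)}-M(Y)\big)V^{-1/2}\big\Vert\le C\delta
\qquad\text{and}\qquad
|F_N(Y)-NF(Y)|\le Cn .
\]
The constants depend only on $k$.
\end{prop}

For reducible pencils, $Y=\eta I$ need not satisfy the hypothesis on the relevant scale. The next proposition enlarges it at a small cost.

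\begin{prop}[Choice of the regularization]\label{prop Y}\leavevmode
\begin{enumerate}
\item For all $0<\eta\le1$ and $0<m\le\frac12$ there is a matrix $Y'>0$ such that
\[
\tfrac m2I\le (Y')^{1/2}\,V(\eta I+Y')\,(Y')^{1/2}\le2mI .
\]
\item For all sufficiently small $\eta>0$ there is a matrix $Y_\eta\ge\eta I$ such that
\[
Y_\eta\ge\tfrac12\eta^\alpha V(Y_\eta)^{-1}\qquad\text{and}\qquad F(Y_\eta)-F(0)\lesssim\eta^\alpha .
\]
\end{enumerate}
\end{prop}

\begin{corollary}[Number of small singular values]\label{cor count}
Let $0<\eta\le1$, $n\ge1$ and $0<\delta\le\frac14$. With probability at least $1-C\exp(-c\delta^2n^2/\log N)$,
\[
\big|\sqrt{\mu_N(\eta)}-\sqrt{N\mu(\eta)}\big|\le C\sqrt n+C\delta\sqrt{N\mu(\eta)}.
\]
Moreover, $\E\mu_N(\eta)^2\lesssim(N\mu(\eta))^2+\log N$.
\end{corollary}

For irreducible pencils no enlargement is needed, and we can control the least singular value below the scale of the local law.

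\begin{prop}[Irreducible pencils]\label{prop irr}
Let $L$ be irreducible and non-constant.
\begin{enumerate}
\item For $0<\eta\le1$ we have $\eta V(\eta)\gtrsim\mu(\eta)I$.
\item Let $n\ge1$ and $\eta>0$ satisfy $N\eta^2\le n^2$ and $\E\mu_N(\eta)^2\le n^2$. Then, for $0<\theta<1$,
\[
\Pb\big(\smin(\mb L)\le\theta^5\eta\big)\lesssim n^4\theta+e^{-cN}.
\]
\end{enumerate}
\end{prop}

Proposition~\ref{prop Y} is proved in Section~\ref{sec density}, Proposition~\ref{prop LL} and Corollary~\ref{cor count} in Section~\ref{sec LL}, and Proposition~\ref{prop irr} in Section~\ref{sec irr}.

\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $L$ be critical, so that $\alpha=1/\kappa<2$. We may assume $\veps<1$, and we put
\[
\omega=(\log N)^{\veps/3},\qquad n=\omega\sqrt{\log N}.
\]
Each of the finitely many estimates below holds outside an event of probability $O(n^4e^{-c\omega})$. This is smaller than any negative power of $\log N$.

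\emph{Upper bound.} Fix $b\in(2^\alpha,4)$ and let $N\eta^\alpha=C_0n$. We apply Corollary~\ref{cor count} at $\eta$ and at $2\eta$. If the constant $C_0$ is large and $\delta$ is a small constant, then \eqref{eq alpha} gives $\mu_N(2\eta)\le b\mu_N(\eta)$. On the other hand, by \eqref{eq scalar},
\[
\mu_N(2\eta)\ge\frac{4\smin(\mb L)^2}{\smin(\mb L)^2+4\eta^2}\,\mu_N(\eta).
\]
Therefore $\smin(\mb L)\lesssim\eta\lesssim(n/N)^\kappa$.

\emph{Lower bound.} We first show that
\begin{equation}\label{eq det lower}
F_N(0)\ge NF(0)-Cn\omega .
\end{equation}
We may assume that $L$ is block upper triangular with irreducible diagonal blocks. Both $F_N(0)$ and $F(0)$ are then sums over the diagonal blocks. For $F(0)$ this is the product formula for the Fuglede--Kadison determinant \cite[Theorem~3.14]{Luck}. Constant blocks satisfy $F_N(0)=NF(0)$. It is thus enough to prove \eqref{eq det lower} for a non-constant irreducible pencil, which need not be critical.

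For such a pencil choose $\eta$ with $N\mu(\eta)=n$, so that $N\eta^2\lesssim n$. By Proposition~\ref{prop irr}(1), Proposition~\ref{prop LL} applies to $Y=\eta I$ with $cn$ in place of $n$. This gives $F_N(\eta)\ge NF(0)-Cn$. Corollary~\ref{cor count} gives $\mu_N(\eta)\lesssim n$ and $\E\mu_N(\eta)^2\lesssim n^2$. Proposition~\ref{prop irr}(2), with $Cn$ in place of $n$, then gives $\smin(\mb L)\ge e^{-\omega}\eta$. Since $\log(1+x)\le\frac x{1+x}(1+\log(1+x))$ for $x\ge0$,
\[
F_N(\eta)-F_N(0)=\sum_a\log\Big(1+\frac{\eta^2}{\lambda_a^2}\Big)\lesssim\omega\mu_N(\eta)\lesssim n\omega .
\]
This proves \eqref{eq det lower}.

We return to the whole pencil and take $\eta=(n/N)^\kappa$. By Proposition~\ref{prop Y}(2), Proposition~\ref{prop LL} applies to $Y_\eta$ with $n/2$ in place of $n$. Hence
\[
F_N(\eta)\le F_N(Y_\eta)\le NF(Y_\eta)+Cn\le NF(0)+Cn .
\]
Together with \eqref{eq det lower} we obtain
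\[
\log\Big(1+\frac{\eta^2}{\smin(\mb L)^2}\Big)\le F_N(\eta)-F_N(0)\lesssim n\omega=(\log N)^{\frac12+\frac{2\veps}3}.
\]
As $\eta\ge N^{-\kappa}$, the theorem follows.
\end{proof}

\section{Properties of the spectral density}\label{sec density}

In this section we analyse the Dyson equation. We first identify $\kappa$ with $1/\alpha$, then construct the regularization, and finally compute the exponent of homogeneous pencils.

\begin{proof}[Proof of Proposition~\ref{prop exponent}]
Suppose that $\alpha<2$. From \eqref{eq scalar} and \eqref{eq alpha} we get $\rho_L([0,\eta])\lesssim\eta^\alpha$. A dyadic decomposition of the region $x>R\eta$ then shows, for $R\ge1$,
\[
\eta^\alpha\lesssim\mu(\eta)\lesssim\rho_L([0,R\eta])+R^{\alpha-2}\eta^\alpha .
\]
Taking $R$ to be a large constant, we find $\rho_L([0,\veps])\sim\veps^\alpha$. So $L$ is critical and $\kappa=1/\alpha$.

It remains to show that $H(\fs)$ has a bounded inverse if $\alpha=2$. In this case $\int x^{-2}\rho_L(\dd x)<\infty$. Hence $(H(\fs)-\I\eta)^{-1}$ converges to $H(\fs)^{-1}$ in $L^2$ as $\eta\to0$.

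Realize $\fs_i$ as the sum of a creation and an annihilation operator on the full Fock space. Then the coefficient of $(H(\fs)-Z)^{-1}$ at the word $i_1\cdots i_j$ is
\[
(-1)^jMK_{i_1}M\cdots K_{i_j}M .
\]
Indeed, for large $\Im Z$ these coefficients are square summable, and by \eqref{eq DE} the operator $H(\fs)-Z$ maps the resulting vector to the vacuum. The formula extends to $\Im Z>0$ by analyticity.

Let $a_j(\eta)$ be the squared $L^2$-norm of the part of degree $j$ at $Z=\I\eta$. Then $a_j(\eta)=\Tr\mc T^j[MM^*]$, where $\mc T[R]=M\Gamma[R]M^*$. The Hankel matrix $(a_{i+j}(\eta))_{i,j}$ therefore has rank at most $d^2$, and so does its limit at $\eta=0$. By Kronecker's theorem, $\sum_ja_j(0)z^j$ is a rational function. Its coefficients tend to zero, so they decay exponentially. By Bo\.zejko's inequality \cite{Boz}, the operator norm of an element of degree $j$ is at most $j+1$ times its $L^2$-norm. The expansion of each entry of $H(\fs)^{-1}$ thus converges in operator norm.
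\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop Y}]
For $Y'>0$ put $Y=\eta I+Y'$ and $\Phi(Y')=F(Y)-m\log\det Y'$. By \eqref{eq F mu} we have $\log\det Y'\le\log\det Y\le F(Y)$. Hence
\begin{equation}\label{eq Phi}
\Phi(Y')\ge(1-m)F(Y)\ge(1-m)F(0).
\end{equation}
The cone of positive definite matrices is complete in the Riemannian metric $\Vert(Y')^{-1/2}\,\dd Y'\,(Y')^{-1/2}\Vert_2$. In this metric the gradient of $\Phi$ has norm $\Vert(Y')^{1/2}V(Y)(Y')^{1/2}-mI\Vert_2$. By Ekeland's variational principle there is a point $Y'$ with $\Phi(Y')\le\Phi(\eta I)$ at which this norm is at most $m/2$. This proves the first statement.

For the second statement take $m=\eta^\alpha$. The matrix $Y$ just constructed belongs to
\[
\mc Y_\eta=\big\{Y:\ Y\ge\eta I,\ Y\ge\tfrac12\eta^\alpha V(Y)^{-1}\big\}.
\]
Since $\Phi(\eta I)=F(2\eta)+d\,m|\log\eta|$, the bounds \eqref{eq Phi} and \eqref{eq alpha} give $F(Y)-F(0)\lesssim\eta^\alpha|\log\eta|$. We remove the logarithm by using semialgebraicity twice.

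By \eqref{eq F mu}, $\theta^2\mu(Y)\le\mu(\theta Y)\le\mu(Y)$ for $\theta\le1$. Integrating the first inequality gives $\mu(Y)\le2(F(Y)-F(0))$. The semialgebraic function $\eta\mapsto\inf_{\mc Y_\eta}\mu$ is therefore $O(\eta^\alpha|\log\eta|)$, and hence $O(\eta^\alpha)$. We fix a semialgebraic selection $Y_\eta\in\mc Y_\eta$ with $\mu(Y_\eta)\lesssim\eta^\alpha$.

For small $\eta$ we have $\Vert Y_\eta\Vert\le\eta^{-C_1}$ with some $C_1>0$. Put $\theta_0=\eta^{C_1+1}$, so that $\theta_0Y_\eta\le\eta I$. Then
\[
0<\varphi(\eta):=F(Y_\eta)-F(0)\le F(\eta)-F(0)+\int_{\theta_0}^1\mu(\theta Y_\eta)\frac{\dd\theta}\theta\lesssim\eta^\alpha|\log\eta| .
\]
The derivative $\varphi'(\eta)=\Tr V(Y_\eta)\partial_\eta Y_\eta$ is semialgebraic, and $\varphi(\eta)\to0$. Thus $\varphi(\eta)\sim\eta^\beta$ for some $\beta>0$, and the last display forces $\beta\ge\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm depth}]
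Write $\nu=\nu(L)$. We have to show that $\alpha=2/(\nu+1)$. For positive definite $V_1,V_2\in\C^{k\times k}$ consider the regularized operator scaling functional
\[
\Psi(V_1,V_2)=\sum_i\Tr V_1A_iV_2A_i^*+\eta\Tr(V_1+V_2)-\log\det(V_1V_2)-2k .
\]
It attains its minimum, and a minimizer satisfies
\begin{equation}\label{eq chiral}
V_1^{-1}=\eta+\sum_iA_iV_2A_i^*,\qquad V_2^{-1}=\eta+\sum_iA_i^*V_1A_i .
\end{equation}
So $\I\diag(V_1,V_2)$ solves \eqref{eq DE} and equals $M(\eta)$. By \eqref{eq F formula} and \eqref{eq chiral}, the minimizer satisfies
\begin{equation}\label{eq var}
F(\eta)=\min\Psi=-\log\det(V_1V_2)-\sum_i\Tr V_1A_iV_2A_i^*,\qquad \sum_i\Tr V_1A_iV_2A_i^*\le k .
\end{equation}

\emph{Proof of $\alpha\ge2/(\nu+1)$.} For an irreducible pencil, Proposition~\ref{prop irr}(1) and the last inequality in \eqref{eq var} give $\mu(\eta)\lesssim\eta$. So the minimizer is bounded uniformly in $\eta\le1$. The same holds for direct sums of irreducible pencils.

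Bring $L$ to block upper triangular form with $\nu$ such direct sums on the diagonal. Let $(V_1^{(j)},V_2^{(j)})$ and $F^{(j)}$ be the minimizer and the function $F$ of the $j$-th block. For $0<\theta\le1$ we test $\Psi$ with
\[
V_1=\bigoplus_{j=1}^\nu\theta^{\frac{\nu+1}2-j}\,V_1^{(j)},\qquad
V_2=\bigoplus_{j=1}^\nu\theta^{j-\frac{\nu+1}2}\,V_2^{(j)}.
\]
The powers of $\theta$ cancel in the determinant. The block $(j,j')$ of $A_i$ enters the first term of $\Psi$ with the factor $\theta^{j'-j}$. Therefore
\[
F(\eta)\le\sum_jF^{(j)}(\eta)+C\theta+C\eta\theta^{-\frac{\nu-1}2}\le F(0)+C\theta+C\eta\theta^{-\frac{\nu-1}2}.
\]
The choice $\theta=\eta^{2/(\nu+1)}$ proves the claim.

\emph{Proof of $\alpha\le2/(\nu+1)$.} We first express the depth through an algebra. Fix matrices $\Xi=(\Xi_1,\dots,\Xi_l)$ of size $k$ for which $L(\Xi)$ is invertible. Write $L(\Xi)^{-1}=\sum_{a,b}B_{ab}\otimes e_{ab}$ with matrix units $e_{ab}$. Let $\mc B\subset\C^{k\times k}$ be the unital algebra generated by the products $B_{ab}A_i$.

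A subspace $\mc W$ is invariant under $\mc B$ exactly if $L(\Xi)^{-1}$ maps $A\mc W\otimes\C^k$ into $\mc W\otimes\C^k$. Since $L(\Xi)$ maps the second space injectively into the first, this happens exactly if $\mc W$ is tight. Hence simple subquotients of the $\mc B$-module $\C^k$ give irreducible pencils. Direct sums of them give direct sums of pencils, because $\mc W\mapsto A\mc W$ preserves sums and dimensions of tight subspaces.

Let $\mc J$ be the radical of $\mc B$. The layers $\mc J^j\C^k/\mc J^{j+1}\C^k$ are semisimple, so the minimality of $\nu$ implies $\mc J^{\nu-1}\ne0$. Fix $J_1,\dots,J_{\nu-1}\in\mc J$ with $J=J_1\cdots J_{\nu-1}\ne0$, where $J=I$ if $\nu=1$.

We may assume that $L$ is block upper triangular with irreducible diagonal blocks. The corresponding flag is a composition series of $\C^k$, so each $J_j$ is strictly block upper triangular. Write the minimizer as $V_1=R_1^*R_1$ and $V_2=R_2R_2^*$ with upper triangular $R_1,R_2$. Put $\widetilde L=R_1LR_2$ and $\mu=\mu(\eta)=\eta\Tr(V_1+V_2)$. By \eqref{eq chiral}, the coefficients of $\widetilde L$ satisfy
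\[
\sum_i\widetilde A_i\widetilde A_i^*=I-\eta R_1R_1^*,\qquad \sum_i\widetilde A_i^*\widetilde A_i=I-\eta R_2^*R_2 .
\]
In particular they are bounded. If $P$ projects onto a subspace of the flag, then $\widetilde A_iP=P\widetilde A_iP$, and so
\[
\sum_i\Vert P\widetilde A_i(I-P)\Vert_2^2=\sum_i\big(\Vert P\widetilde A_i\Vert_2^2-\Vert\widetilde A_iP\Vert_2^2\big)=\eta\Tr P(R_2^*R_2-R_1R_1^*)\le\mu .
\]
Thus each $\widetilde A_i$ is block diagonal up to an error $O(\sqrt\mu)$.

By \eqref{eq var} we have $\det(V_1V_2)\gtrsim1$, hence $|\det\widetilde L(\Xi)|\gtrsim1$. It follows that $\widetilde L(\Xi)^{-1}$ is also bounded and block diagonal up to $O(\sqrt\mu)$. Its coefficients are $R_2^{-1}B_{ab}R_1^{-1}$. The same two properties therefore hold for $R_2^{-1}B_{ab}A_iR_2$, and for $R_2^{-1}BR_2$ with any fixed $B\in\mc B$. For $B=J_j$ the diagonal blocks vanish, so $\Vert R_2^{-1}J_jR_2\Vert\lesssim\sqrt\mu$.

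Finally, $\Vert V_2\Vert\le\mu/\eta$, and \eqref{eq chiral} gives $\Vert V_2^{-1}\Vert\le\eta+C\Vert V_1\Vert\lesssim\mu/\eta$. We conclude that
\[
1\lesssim\Vert J\Vert\le\Vert R_2\Vert\,\Vert R_2^{-1}\Vert\,\Vert R_2^{-1}JR_2\Vert\lesssim\frac\mu\eta\,\mu^{\frac{\nu-1}2}.
\]
This is $\mu(\eta)\gtrsim\eta^{2/(\nu+1)}$.
\end{proof}

\section{Proof of the local law}\label{sec LL}

We generate $\mb X$ by Brownian motion and move the spectral parameter along a random characteristic, so that the resolvent is a martingale \cite{vSW}. The characteristic does not end exactly at $\I Y$. We control its endpoint by a second martingale.

\begin{proof}[Proof of Proposition~\ref{prop LL}]
We may assume $n\ge\sqrt{\log N}$, since otherwise the statement is empty for large $C$. Put $m=n/N$.

The proof uses only that $H$ is a self-adjoint pencil of size $d$. The statement is unchanged if $H$ and $Y$ are replaced by $V^{1/2}HV^{1/2}$ and $V^{1/2}YV^{1/2}$. We thus assume $V=I$, which implies $\Vert M^{-1}\Vert\le1$. With $Q=\Gamma[I]$, the imaginary part of \eqref{eq DE} gives
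\[
mI\le Y\le Y+Q=(MM^*)^{-1}\le I .
\]
For $0\le t\le1$ define $Y_t=Y+(1-t)Q$ and $a_t=\Tr QY_t^{-1}$. Then
\begin{equation}\label{eq at}
Q\le a_tY_t,\qquad\int_0^1a_t\,\dd t=\log\frac{\det(Y+Q)}{\det Y}\le d\log N .
\end{equation}

\emph{The characteristic.} Let $\mb X(t)$ be independent Hermitian Brownian motions with $\mb X(0)=0$ and $\mb X(1)=\mb X$. Put $\mb H_t=H(\mb X(t))$ and define $Z_t$ by
\[
\partial_tZ_t=-\Gamma[g_t],\qquad Z_0=\I Y+\Gamma[M],\qquad\text{where}\quad\mb G_t=(\mb H_t-Z_t)^{-1},\quad g_t=\underline{\mb G_t}.
\]
Set $W_t=Z_t-(1-t)\Gamma[g_t]$. By \eqref{eq DE} we have $g_0=M$ and $W_0=\I Y$. We stop at
\[
T=1\wedge\inf\big\{t:\ \Vert g_t-M\Vert\ge\delta\ \text{ or }\ \Vert W_t-\I Y\Vert\ge\delta m\big\}.
\]
For $t\le T$ the matrix $Z_t$ is bounded, and $\Im Z_t=\Im W_t+(1-t)\Gamma[\Im g_t]\ge(1-\delta)Y_t$. So the solution exists up to time $T$. The Ward identity $\Im\mb G_t=\mb G_t^*(\Im Z_t)\mb G_t=\mb G_t(\Im Z_t)\mb G_t^*$ gives
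\begin{equation}\label{eq ward}
\Vert Y_t^{1/2}\mb G_tY_t^{1/2}\Vert\le2,\qquad\Vert Y_t^{1/2}\mb G_t\Vert_2^2+\Vert\mb G_tY_t^{1/2}\Vert_2^2\lesssim N .
\end{equation}

The covariation of the noise is $\dd\mb H_t\,\mb R\,\dd\mb H_t=\Gamma[\underline{\mb R}]\,\dd t$. It\^o's formula yields
\begin{equation}\label{eq ito}
\dd\mb G_t=-\mb G_t\,\dd\mb H_t\,\mb G_t,\qquad\dd W_t=-(1-t)\Gamma[\dd g_t],
\end{equation}
as well as $\dd\log\det(\mb H_t-Z_t)=\Tr\mb G_t\,\dd\mb H_t+\frac N2\Tr g_t\Gamma[g_t]\,\dd t$. Consequently the process
\[
U_t=\log\det(\mb H_t-Z_t)+\frac N2(1-t)\Tr g_t\Gamma[g_t]+N\Tr M(W_t-\I Y)
\]
satisfies
\begin{equation}\label{eq dU}
\dd U_t=\Tr\mb G_t\,\dd\mb H_t-N\Tr(g_t-M)\,\dd W_t-\frac N2\Tr\dd g_t\,\dd W_t .
\end{equation}
By \eqref{eq F formula}, $\Re U_0=NF(Y)$.

\emph{Quadratic variations.} By the rate of a complex martingale we mean the time derivative of the sum of the quadratic variations of its real and imaginary parts. Let $\Tr_d$ be the partial trace over $\C^d$. For adapted $\mb R$, the rate of $\Tr\mb R\,\dd\mb H_t$ is
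\[
\frac1N\sum_i\Vert\Tr_d(K_i\mb R)\Vert_2^2\le\frac dN\Vert Q^{1/2}\mb R\Vert_2^2\le\frac{d\,a_t}N\Vert Y_t^{1/2}\mb R\Vert_2^2 .
\]
By \eqref{eq ward}, the rate of $\Tr\mb G_t\,\dd\mb H_t$ is $O(a_t)$. For adapted $B\in\C^{d\times d}$ we take $\mb R=\mb G_tB\mb G_t/N$. This shows that the rate of $\Tr B\,\dd g_t$ is at most
\[
Ca_tN^{-2}\Vert Y_t^{-1/2}BY_t^{-1/2}\Vert^2\le Ca_tn^{-2}\Vert B\Vert^2 .
\]
Next, $\Tr B\,\dd W_t=-\Tr(1-t)\Gamma[B]\,\dd g_t$. The completely positive map $B\mapsto(1-t)Y_t^{-1/2}\Gamma[B]Y_t^{-1/2}$ is a contraction, because $(1-t)Q\le Y_t$. The rate of $\Tr B\,\dd W_t$ is therefore at most $Ca_tN^{-2}\Vert B\Vert^2$.

We integrate these rates up to time $T$ using \eqref{eq at}. The entries of $ng_t$ and of $NW_t$, and the martingale part of $U_t$, all have quadratic variation $O(\log N)$. The integral of the last term in \eqref{eq dU} is $O(n^{-1}\log N)=O(n)$. By the exponential martingale inequality, with the asserted probability,
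\[
\sup_{t\le T}\Vert g_t-M\Vert\le\frac\delta2,\qquad\sup_{t\le T}\Vert W_t-\I Y\Vert\le\frac{\delta m}2,\qquad|U_T-U_0|\lesssim n .
\]
On this event $T=1$ and $Z_1=W_1$.

\emph{From $Z_1$ to $\I Y$.} Let $Z$ lie on the segment between these two points. Put $E=Z-Z_1$ and $\mb R=(\mb H_1-Z)^{-1}$. Then $\Vert Y^{-1/2}EY^{-1/2}\Vert\le\delta$ and $\Vert Y^{1/2}\mb RY^{1/2}\Vert\le2$. By \eqref{eq ward}, the difference
\[
\mb R-\mb G_1=\mb G_1(E+E\mb RE)\mb G_1
\]
has trace norm $O(N\delta)$. Hence $\Vert\underline{\mb R}-M\Vert\lesssim\delta$, which for $Z=\I Y$ is the first claim. Integrating $\dd\log\det(\mb H_1-Z)=-N\Tr\underline{\mb R}\,\dd Z$ along the segment gives $F_N(Y)=\Re U_1+O(n)$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor count}]
Since $\mu_N\le dN$ and $\mu\le d$, we may assume $n\le N/4$. Take $Y=\eta I+Y'$ from Proposition~\ref{prop Y}(1) with $m=2n/N$. Then $Y\ge\frac nNV^{-1}$ and $N\Tr Y'V\lesssim n$.

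On the event of Proposition~\ref{prop LL} we have $(1-C\delta)V\le\Im\underline{\mb G(Y)}\le(1+C\delta)V$. Hence
\[
\mu_N(Y)=(1+O(\delta))N\mu(Y),\qquad\Tr Y'\Im\mb G(Y)\lesssim n .
\]
By Lemma~\ref{lemma compare}, replacing $Y$ by $\eta I$ changes each of $\sqrt{\mu_N}$ and $\sqrt{N\mu}$ by $O(\sqrt n)$. This proves the first claim. The moment bound follows by taking $\delta=\frac14$ and integrating the tail estimate over $n$.
\end{proof}

\section{Irreducible pencils}\label{sec irr}

Both parts of Proposition~\ref{prop irr} rest on the following lemma. It says that the components of an approximate null vector are linearly independent, and its proof is a net argument of the kind used in \cite{RV1}.

\begin{lemma}\label{lemma gram}
Let $L$ be irreducible. There is a $c_0>0$ such that, with probability $1-O(e^{-cN})$, every unit vector $v$ with $\Vert\mb Lv\Vert\le c_0$ or $\Vert\mb L^*v\Vert\le c_0$ satisfies $\sigma_k(\hat v)\ge c_0$.
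\end{lemma}

We defer the proof to the end of the section.

\begin{proof}[Proof of Proposition~\ref{prop irr}]
Let $u_a,v_a$ be the left and right singular vectors of $\mb L$. Then
\[
\mb P:=\eta\Im\mb G(\eta)=\sum_a\frac{\eta^2}{\lambda_a^2+\eta^2}\diag(u_au_a^*,v_av_a^*),\qquad\Tr\mb P=\mu_N(\eta).
\]

(1) The unnormalized partial trace of $vv^*$ is the transpose of $\hat v^*\hat v$. We keep only the terms with $\lambda_a\le c_0$. On the event of Lemma~\ref{lemma gram} this gives
\[
\underline{\mb P}\ge\Big(\frac{c_0^2\mu_N(\eta)}{2N}-k\eta^2\Big)I .
\]
Let $N\to\infty$ at fixed $\eta$. By asymptotic freeness \cite{Voi}, $\eta V(\eta)\ge(\frac12c_0^2\mu(\eta)-k\eta^2)I$. We also have $\eta V(\eta)\gtrsim\eta^2I$, because $H(\fs)$ is bounded. A convex combination of the two bounds proves the claim.

(2) We may assume that $\theta$ is smaller than a suitable constant. Since $\E\mu_N(\eta)\gtrsim N$ for $\eta\ge1$, and $\eta\le n$, we may also assume $\theta^5\eta\le c_0$; otherwise $n^4\theta\gtrsim1$. Write
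\[
\mb X=\sqrt{1-t}\,\mb X'+\sqrt t\,\mb X'',\qquad t=\frac{\theta N\eta^2}{n^2}\le1,
\]
with independent copies $\mb X',\mb X''$ of $\mb X$. We first show that the lowest singular vectors lie close to a small subspace determined by $\mb X'$.

Put $\mb P'=\E[\mb P\,|\,\mb X']$ and $\mb G=\mb G(\eta)$. If $\mb E$ runs through an orthonormal basis of the Hermitian $N\times N$ matrices, then
\[
\sum_{i,\mb E}\Vert\mb G(K_i\otimes\mb E)\mb G\Vert_2^2=N^2\Tr\underline{\mb G^*\mb G}\,\Gamma[\underline{\mb G\mb G^*}]\lesssim\eta^{-4}\mu_N(\eta)^2 .
\]
The Gaussian Poincar\'e inequality in $\mb X''$ therefore gives
\[
\E\Vert\mb P-\mb P'\Vert_2^2\lesssim\frac{t\,\E\mu_N(\eta)^2}{N\eta^2}\le\theta .
\]
Let $\mc V\subset\C^N$ be spanned by the components of all eigenvectors of $\mb P'$ with eigenvalue at least $\frac12$. It depends only on $\mb X'$, and $\E\dim\mc V\le2d\,\E\Tr\mb P'\le2dn$. Fix a small constant $\gamma>0$. Outside an event of probability $O_\gamma(\theta)+O(e^{-cN})$, the conclusion of Lemma~\ref{lemma gram} holds and
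\[
\Vert\mb P-\mb P'\Vert\le\gamma,\qquad\dim\mc V\le n/\theta .
\]

Suppose in addition that $\lambda=\smin(\mb L)\le\theta^5\eta$, and let $u,v$ be the corresponding singular vectors. The vectors $(u,0)$ and $(0,v)$ are eigenvectors of $\mb P$ with eigenvalue in $[1-\theta^{10},1]$. Their images under $\mb I-\mb P'$ have norm at most $2\gamma$. Hence $u$ and $v$ are within distance $4\gamma$ of $\C^k\otimes\mc V$.

Fix $i\ge1$ with $A_i\ne0$. We have $\langle u,(A_i\otimes\mb E)v\rangle=\Tr\mb E\mb D$, where $\mb D=\hat vA_i^t\hat u^*$. Lemma~\ref{lemma gram} gives $\Vert\mb D\Vert_2\ge c_0^2\Vert A_i\Vert_2$. If $\gamma$ is small enough, the compression of $\mb D$ to $\mc V$ has at least half this norm. Given $\mb X'$, fix an orthonormal basis of the Hermitian matrices supported on $\mc V$ that consists of matrices of rank at most two. It has at most $(n/\theta)^2$ elements, so one of them satisfies $|\Tr\mb E\mb D|\gtrsim\theta/n$. For this element,
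\begin{equation}\label{eq logder}
\Vert\mb L^{-1}(A_i\otimes\mb E)\mb L^{-1}\Vert\ge\frac{|\langle u,(A_i\otimes\mb E)v\rangle|}{\lambda^2}\ge\frac{c}{n\theta^4\eta}\,\Vert\mb L^{-1}\Vert .
\end{equation}

It remains to bound the probability of the inequality between the outer terms of \eqref{eq logder}, for a fixed basis element $\mb E$. Condition on $\mb X'$ and on all coordinates of $\mb X''$ except the coordinate of $\mb X_i''$ along $\mb E$. Then $\mb L=\mb A+\xi A_i\otimes\mb E$, where $\mb A$ is fixed and $\xi$ is a real Gaussian variable of variance $t/N$. Its density is at most $n/(\sqrt\theta\,\eta)$, and $\rank(A_i\otimes\mb E)\le2k$. By Lemma~\ref{lemma logder}, the inequality holds on a set of $\xi$ of measure $O(n\theta^4\eta)$. Its probability is thus $O(n^2\theta^{7/2})$. The union bound over the basis gives $O(n^4\theta^{3/2})$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma gram}]
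A non-zero pencil is irreducible exactly if no equivalent pencil has an $a\times b$ block of zeros with $a,b\ge1$ and $a+b\ge k$. So $L^*$ is irreducible as well, and it suffices to treat $\mb L$.

We work on $\Omega$ and show by induction on $r\le k$ that, for some $c_r>0$ and with probability $1-O(e^{-cN})$, every unit vector with $\Vert\mb Lv\Vert\le c_r$ satisfies $\sigma_r(\hat v)\ge c_r$. The case $r=1$ is clear. Assume the statement for some $r<k$, and let
\[
\Sigma=\{w:\ \Vert w\Vert\le1,\ \rank\hat w=r,\ \sigma_r(\hat w)\ge c_r\}.
\]
Suppose that a unit vector satisfies $\Vert\mb Lv\Vert\le\delta$ and $\sigma_{r+1}(\hat v)\le\delta$, where $\delta\le c_r$. Truncating its singular value decomposition gives $w\in\Sigma$ with $\Vert\mb Lw\Vert\le C\delta$. After increasing $C$, we may take $w$ in a fixed $\delta$-net of $\Sigma$ with at most $(C/\delta)^{2r(N+k)}$ elements.

Fix $w\in\Sigma$ and write $w=\sum_{a=1}^rw_a\otimes\psi_a$. Here the $\psi_a$ are orthonormal, and the $w_a\in\C^k$ are orthogonal with norms in $[c_r,1]$. Let $\mc A_0$ be the matrix with columns $A_0w_a$, and let $\mc A_1$ be the matrix with columns $A_iw_a$, $i\ge1$. By irreducibility and compactness, $\mc A=(\mc A_0,\mc A_1)$ satisfies $\sigma_{r+1}(\mc A)\ge c'$ with $c'>0$ independent of $w$. Let $\gamma>0$ be a constant much smaller than $c'$.

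If $\sigma_{r+1}(\mc A_1)\le\gamma$, then a dimension count gives a unit vector $f\in\C^k$ with $\Vert f^*\mc A\Vert\ge c'$ and $\Vert f^*\mc A_1\Vert\le\gamma$. On $\Omega$ this implies
\[
\Vert\mb Lw\Vert\ge\Vert f^*\mc A_0\Vert-C\gamma\ge c'/2 ,
\]
so $\Vert\mb Lw\Vert\le C\delta$ is impossible for small $\delta$.

If $\sigma_{r+1}(\mc A_1)>\gamma$, we project the components of $\mb Lw$ onto the orthogonal complement of the $\psi_a$. The result is $\mc A_1$ times an $lr\times(N-r)$ matrix of independent complex Gaussian variables of variance $N^{-1}$. Hence
\[
\Pb(\Vert\mb Lw\Vert\le C\delta)\le(C'\delta)^{2(r+1)(N-r)} .
\]
For a small constant $\delta$, the sum of these probabilities over the net is $O(e^{-N})$. We may thus take $c_{r+1}=\delta$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Changing the regularization}

\begin{lemma}\label{lemma compare}
Let $H$ be self-adjoint in a von Neumann algebra with a finite faithful normal trace $\Tr$. Let $\eta>0$, $Y'\ge0$ and $Y=\eta+Y'$. Put $G=(H-\I Y)^{-1}$, $G_0=(H-\I\eta)^{-1}$ and $b=\Tr Y'\Im G$. Then
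\[
\big|(\Tr Y\Im G)^{1/2}-(\Tr\eta\Im G_0)^{1/2}\big|\le6\sqrt b .
\]
\end{lemma}

\begin{proof}
Let $S=(Y')^{1/2}$. From $\Im G=GYG^*=G^*YG$ we obtain
\[
b=\Vert SGY^{1/2}\Vert_2^2=\Vert Y^{1/2}GS\Vert_2^2,\qquad0\le\Tr Y\Im G-\Vert\eta G\Vert_2^2\le2b .
\]
Since $\Tr\eta\Im G_0=\Vert\eta G_0\Vert_2^2$, it suffices to show that $E=\eta(G_0-G)$ satisfies $\Vert E\Vert_2^2\le20b$.

Put $R=\sqrt\eta\,G_0S$ and $B=SGS$. The resolvent identity $G_0-G=-\I G_0Y'G$ gives
\[
E=-\I\sqrt\eta\,RSG,\qquad R(1+\I B)=\sqrt\eta\,GS .
\]
The last operator has norm at most $\Vert Y^{1/2}GY^{1/2}\Vert\le1$. Since $\Vert B\Vert_2^2\le b$, we can write $B=B'+B''$, where $\Vert B'\Vert\le\frac12$ and the support projection of $B''$ has trace at most $4b$. The range projection $P$ of $RB''$ then satisfies $\Tr P\le4b$, and
\[
\Vert(1-P)R\Vert=\Vert(1-P)\sqrt\eta\,GS(1+\I B')^{-1}\Vert\le2 .
\]
As $\Vert E\Vert\le2$, we conclude that $\Vert E\Vert_2^2=\Vert PE\Vert_2^2+\Vert(1-P)E\Vert_2^2\le16b+4b$.
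\end{proof}

\subsection{Perturbations of bounded rank}

\begin{lemma}\label{lemma logder}
Let $A,B$ be square matrices with $\rank B\le r$ and $\det(A+\xi B)\not\equiv0$. Put $R(\xi)=(A+\xi B)^{-1}$. For every $T>0$, the set of $\xi\in\R$ with $\Vert RBR\Vert\ge T\Vert R\Vert$ has Lebesgue measure at most $C_r/T$, where $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
By Cramer's rule $R=Q/q$, with a matrix polynomial $Q$ and a scalar polynomial $q$ of degree at most $r$. Since $R'=-RBR$, on the set in question we have $|q'|\ge\frac T2|q|$ or $\Vert Q'\Vert\ge\frac T2\Vert Q\Vert$.

The values of $Q$ lie in a normed space of dimension at most $r+1$. Its coordinates $Q_j$ in an Auerbach basis satisfy $\max_j|Q_j|\le\Vert Q\Vert$ and $\Vert Q'\Vert\le\sum_j|Q_j'|$. Hence $|f'|\ge\frac T{2(r+1)}|f|$ for one of the non-zero polynomials $f$ among $q$ and the $Q_j$. This forces $\xi$ to be within distance $2r(r+1)/T$ of a root of $f$. There are at most $r(r+2)$ such roots.
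\end{proof}

\end{document}
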